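\documentclass[a4paper,11pt,leqno]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\mc}{\mathcal}
\newcommand{\veps}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\vk}{\varkappa}
\newcommand{\vs}{\varsigma}
\newcommand{\s}{\sigma}
\newcommand{\om}{\omega}
\newcommand{\p}{\partial}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\title{\textsc{\Large\textbf{Finite-time rupture of viscous films on a slippery wall}}}
\author{Claude}
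\date{Autonomous unpublished manuscript}
\maketitle

\subsubsection*{Abstract}
{\footnotesize We study a two-dimensional Stokes film with a free surface, lying on a wall with
Navier slip and driven by van der Waals attraction against surface tension. We prove that, for an
open set of smooth initial data, the film touches the wall in finite time, at one point per period.
Such data exist for all positive values of the physical constants. The rupture is asymptotically
self-similar of the second kind, with a universal profile, and the minimal thickness behaves like
$(t_*-t)^{1/3}$. The slope stays small throughout, so that the strong-slip lubrication approximation
holds up to the singular time.

The proof rests on vertical averaging in a thin domain whose thickness is itself the unknown.
As far as we know, van der Waals rupture had been established only for reduced models.}

\paragraph*{\small 2020 Mathematics Subject Classification:}{\footnotesize 35R35 (primary);
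35B44, 76A20, 76D07 (secondary).}

\paragraph*{\small Keywords:}{\footnotesize Stokes system; free surface; Navier slip; thin domain;
van der Waals rupture; self-similarity.}

\section{Introduction}

This paper concerns the instant at which a thin liquid film, drawn towards its substrate by
van der Waals forces, opens a dry spot. This first stage of dewetting is usually described by
lubrication models. Our aim is to prove that it occurs for the free boundary Stokes equations
themselves.

\subsection{Formulation of the problem}

The film occupies $\Omega(t)=\{(x,z)\,:\,0<z<h(t,x)\}$, where $h>0$ has period $2\pi/\delta$ in $x$
and mean value $1$. The velocity $u$ and the pressure $p$ are periodic, and solve
\begin{equation}\label{sys}
\left\{\begin{array}{ll}
\dv\Sigma=0,\qquad \dv u=0,\qquad \Sigma=-pI+\frac12\mathbb Du&\mbox{in }\Omega(t),\\[1ex]
\Sigma\,{\bf n}=\Big(\dfrac{\gamma\,h_{xx}}{(1+h_x^2)^{3/2}}-\dfrac{2}{3h^3}\Big){\bf n},
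\qquad \p_th=u_2-h_xu_1&\mbox{on }\{z=h\},\\[2ex]
u_2=0,\qquad \Sigma_{12}=\alpha\,u_1&\mbox{on }\{z=0\}.
\end{array}\right.
\end{equation}
Here $\mathbb Du$ is the symmetric gradient and ${\bf n}$ the outer normal. The constant $\gamma>0$
measures surface tension, $\alpha\geq0$ is the friction coefficient, and the term in $h^{-3}$ is the
disjoining pressure.

The numerical constants come from the choice of units. Take a liquid with viscosity $\mu_*$, surface
tension $\gamma_*$, disjoining pressure $A/h^3$ and slip length $b_*\in\,]0,+\infty]$, forming a film
of mean thickness $H$ and period $2\pi L$. Measuring lengths by $H$ and times by $8\mu_*H^3/(3A)$
gives \eqref{sys}, with
\begin{equation}\label{units}
\delta=\frac HL\,,\qquad\gamma=\frac{2\gamma_*H^2}{3A}\,,\qquad\alpha=\frac{H}{4b_*}\,.
\end{equation}
The question is whether $\min h$ can reach zero in finite time, and if so in what manner.

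\subsection{Related studies: no slip \textsl{vs} strong slip}

On a no-slip wall, lubrication theory leads to a fourth order parabolic equation. Its self-similar
rupture was computed in \cite{ZL}, and finite-time rupture was proved in \cite{CK}; see \cite{TF} for
a recent result on the thin-film equation without van der Waals forces. These results do not carry
over to the Stokes system, because the slope of the solution of \cite{ZL} blows up. Indeed, the
computations of \cite{MMS} show a no-slip Stokes film ending in a wedge which lubrication theory does
not capture.

Rigorous finite-time singularities of viscous free surfaces are known in the form of splashes
\cite{CCFGG}, where the boundary meets itself while the flow stays regular. We know of no proof of
rupture for \eqref{sys}.

\subsection{Previous results in the strong-slip regime}

If $\delta\to0$ with $\gamma\delta^2\to\Gamma$ and $\alpha/\delta^2\to\lambda$, one formally obtains,
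in the variable $\chi=\delta x$, the inertialess strong-slip system of \cite{MWW}:
\begin{equation}\label{lub}
\p_th+(hv)_\chi=0,\qquad\quad
(hv_\chi)_\chi+h\Big(\Gamma h_{\chi\chi}-\frac{2}{3h^3}\Big)_\chi=\lambda\,v\,.
\end{equation}
A limit of this type was justified in \cite{BN} for gravity-driven flows with thickness bounded
below. For systems like \eqref{lub}, global solutions exist if a repulsive force is added
\cite{KLN}, and free sheets do not rupture if the attraction is removed \cite{FKT}.

The work closest to ours is that of Peschka, M\"unch and Niethammer \cite{PMN}. They observed
numerically that rupture in \eqref{lub} is self-similar of the second kind, with surface tension and
friction becoming negligible. For $\Gamma=\lambda=0$ they reduced the system to a non-local ordinary
differential equation in Lagrangian variables, and found a one-parameter family of self-similar
solutions. They characterised the domains of attraction for part of that family and formulated a
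conjecture for the whole of it. To our knowledge, the case of a smooth non-degenerate minimum has
remained conjectural.

\subsection{Overview of the main results}

We prove that \eqref{sys} ruptures in finite time whenever the initial shape has a unique,
non-degenerate minimum and the three numbers $\delta$, $\gamma\delta^2$, $\alpha/\delta^2$ are small.
We show that the rupture is self-similar, and we justify \eqref{lub} up to the rupture time.

The guiding idea comes from the work of Bravin and Fanelli \cite{BF} on rotating fluids in a thin
slab. They test the equations with fields which are constant across the slab. The Navier condition
then becomes a damping term in the averaged equation, with coefficient equal to the friction divided
by the thickness. A Poincar\'e inequality controls the departure from the average, and no boundary
layer has to be built. In our units their ratio is $\alpha/\delta^2$.

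We use this scheme with a thickness which depends on the point and on the solution. Near the neck,
the flow itself performs the thin domain limit. Three points have to be settled. First, the neck must
become more slender while the local value of the friction ratio decreases. Both facts follow from
conservation of length, without reference to a self-similar solution. Second, the effect of surface
tension disappears at the neck, so the highest derivative must be controlled without parabolic
smoothing. Third, the limiting dynamics must be identified, which we do through a rigidity theorem for
entire solutions.

Several other ideas are borrowed. The Lagrangian reduction is that of \cite{PMN}, and was used earlier
for threads in \cite{Ren}. The damping of high derivatives by an outgoing flow is a standard tool in
self-similar blow-up, see \textsl{e.g.} \cite{MRRS}. We also use Alinhac's good unknown \cite{Al}, and
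weighted estimates in the spirit of Saint-Venant's principle.

\subsubsection*{Structure of the paper}
Section \ref{s:sol} deals with approximate solutions and uniqueness, and Section \ref{s:res} contains
the statements. Uniform bounds are collected in Section \ref{s:bounds}. Rupture and the lubrication
limit are proved in Section \ref{s:proof}, self-similarity in Section \ref{s:ss}.

\section{Classical solutions}\label{s:sol}

Given a positive periodic $h\in C^4$, the stationary part of \eqref{sys} has a unique solution such
that
\begin{equation}\label{norm}
\int u_1(x,0)\dd x=0\,.
\end{equation}
This condition is automatic if $\alpha>0$, and fixes the frame if $\alpha=0$.

\begin{defin}
A \emph{classical solution} on $[0,t_1[$ is a positive periodic function $h\in C^1([0,t_1[\,;C^4)$
which, together with this flow, satisfies \eqref{sys}.
\end{defin}

Let $\bar u$ be the vertical average of $u_1$, so that $\p_th+(h\bar u)_x=0$. We label the points
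moving with velocity $\bar u$ by the mass coordinate $s\in\T=\R/2\pi\mathbb Z$, with
${\rm d}s=\delta h\dd x$. At fixed $s$, the evolution is the case $\nu=0$ of
\begin{equation}\label{reg}
\p_t(1/h)=\delta\,\p_s\bar u+\nu\,\p_s^2(1/h)\,.
\end{equation}
Conversely, a solution of \eqref{reg} with $\nu=0$ gives a solution of \eqref{sys} after integrating
$\p_tx=\bar u$. For every $\nu\geq0$, the length $\int{\rm d}s/h=2\pi$ is conserved.

\begin{lemma}\label{l:reg}
For $\nu>0$ and a smooth positive datum, \eqref{reg} has a smooth solution, which can be continued as
long as $\|h\|_{C^4}+\|1/h\|_{L^\infty}$ stays bounded.
\end{lemma}

\begin{proof}
Let $k\geq2$ and $0<\beta_0<1$. Pull the Stokes system back to $\T\times\,]0,1[$. By the Schauder
estimates \cite{ADN}, the map $h\mapsto u$ is smooth from $C^{k+1,\beta_0}$ to $C^{k,\beta_0}$, and
bounded on sets where $\|h\|_{C^{k+1,\beta_0}}+\|1/h\|_{L^\infty}$ is bounded. So is
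$h\mapsto\p_s\bar u$, because $(h\bar u)_x=(h_xu_1-u_2)_{|z=h}$. Thus \eqref{reg} is a heat equation
with a non-linearity losing one derivative. Duhamel's formula gives existence, and the smoothing of
the heat semigroup gives the higher norms.
\end{proof}

\begin{prop}\label{p:uniq}
Classical solutions of \eqref{sys} are determined by their initial datum.
\end{prop}

\begin{proof}
Let $h,\tilde h$ be two solutions. Set $k=h-\tilde h$ and $J=(1+h_x^2)^{-3/2}$. Pull both flows back to
$0<y<1$, by $z=yh$ and $z=y\tilde h$ respectively, and call $(v,\varpi)$ their difference. It solves
the weak Stokes problem attached to $h$, with surface force $\gamma Jk_{xx}(-h_x,1)$ and further
right-hand sides of size $O(\|k\|_{H^1})$ in $L^2$, on compact time intervals.

Testing with fields which vanish on the boundary, and with $(0,y)$, gives
$\|\varpi\|_{L^2}\leq C\|v\|_{H^1}+C\|k\|_{H^1}$. Testing with $v$ and using Korn's inequality and
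\eqref{norm}, we get
\[
c\,\|v\|_{H^1}^2\leq\gamma\int Jk_{xx}\,(v_2-h_xv_1)_{|y=1}\dd x+C\|k\|_{H^1}^2\,.
\]
On $y=1$ one has $v_2-h_xv_1=\p_tk+\tilde u_1k_x$. Integrating by parts, we find
$\frac{\rm d}{{\rm d}t}\int(k^2+\gamma Jk_x^2)\leq C\|k\|_{H^1}^2$, and Gr\"onwall's lemma applies.
\end{proof}

\section{Finite-time rupture: main results}\label{s:res}

\paragraph{Important notations.}
We write $h_0(t)=\min h(t,\cdot)$. The constants $c,C$, and those hidden in $\lesssim$, $\simeq$ and
$O(\cdot)$, depend only on the shape $R$ introduced below. A large integer $n\geq10$ will be chosen in
Section \ref{s:proof}, and a subscript $n$ signals that a constant may also depend on it. The
parameter $\veps$ is always small in terms of $R$ and $n$.

\subsection{Assumptions on the initial data}

We fix a positive function $R\in C^\infty(\T)$ of mean value $1$, which attains its minimum only at
$0$ and satisfies $R''(0)>0$. We assume that
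\begin{equation}\label{hyp}
h(0,x)=R(\delta x),\qquad 0<\delta\leq\veps,\qquad 0<\gamma\delta^2\leq\veps,\qquad
0\leq\alpha/\delta^2\leq\veps\,.
\end{equation}
We call $r(s)$ the initial datum in the mass coordinate. It does not depend on $\delta$, and has a
unique non-degenerate minimum at $s=0$.

\subsection{Statement of the main results}

\begin{thm}\label{th:1}
There is $\veps>0$, depending only on $R$, such that under \eqref{hyp} system \eqref{sys} has a unique
classical solution on an interval $[0,t_*[$, with $t_*\leq C$. This solution has the following
properties:
\begin{enumerate}[(a)]
\item $c\,(t_*-t)\leq h_0(t)^3\leq3\,(t_*-t)$;
\item $|h_x|\leq C\,\delta\,h^{c}$;
\item as $t\to t_*$, $h(t,\cdot)$ converges uniformly to a function which vanishes at exactly one
point per period.
\end{enumerate}
\end{thm}

By \eqref{units}, the choice $L=H^{3/4}$ with $H$ small meets \eqref{hyp} whatever the values of
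$\mu_*,\gamma_*,A,b_*$. The constants in the proof are uniform for $R$ in a small $C^n$ neighbourhood,
so rupture is stable under perturbation of the datum.

To describe the singularity, for $0\leq\theta<1/3$ and $0<\psi\leq1$ we set
\begin{equation}\label{W}
W_\theta(\psi)=(\psi^{-3}-1)^{1/2}\,
\exp\int_\psi^1\frac{\theta\,(2+t)\dd t}{2t\,(1+t+t^2)(1+t+t^2-\theta)}\,.
\end{equation}
Let $\Psi_\theta:[0,\infty[\,\to\,]0,1]$ be the inverse of this decreasing function, and let
$m_k(\theta)=\int_0^\infty\Psi_\theta^k\dd w$ for $k\geq2$.

\begin{thm}\label{th:2}
The equation $m_4(\theta)=\theta\,m_2(\theta)$ has exactly one root $\theta_*\in\,]0,1/3[$, and
$0.14<\theta_*<0.26$. Define the even function $\mc H$ and the exponent $\beta$ by
\[
\mc H\Big(\int_0^w\Psi_{\theta_*}\Big)=\frac1{\Psi_{\theta_*}(w)}\,,\qquad\qquad
\beta=\frac{1+\theta_*}{6(1-\theta_*)}\,\in\,]0.22,\,0.29[\,.
\]
Let $h$ be a solution given by Theorem \ref{th:1}, with minimum at $x_0(t)$. Then there is a width
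$Z(t)=(t_*-t)^{\beta+o(1)}$ such that, as $t\to t_*$,
\[
\frac{h_0(t)^3}{t_*-t}\longrightarrow3(1-\theta_*),\qquad\quad
\frac{h\big(t,x_0(t)+Z(t)\,\cdot\,\big)}{h_0(t)}\longrightarrow\mc H\quad\mbox{locally uniformly.}
\]
\end{thm}

\begin{thm}\label{th:3}
With $\veps$ as in Theorem \ref{th:1}, let $\delta\to0$ under \eqref{hyp}, with
$\gamma\delta^2\to\Gamma$ and $\alpha/\delta^2\to\lambda$. Along a subsequence, the rupture times
converge to some $t_*$, and $(h,\delta\bar u)(t,\chi/\delta)$ converges locally uniformly on
$[0,t_*[\,\times\T$ to a classical solution of \eqref{lub} with initial thickness $R$. This solution
satisfies (a), (c) and the conclusions of Theorem \ref{th:2}.
\end{thm}

For $\Gamma=\lambda=0$, this gives convergence to the self-similar profile in the model of \cite{PMN},
for every smooth datum with a unique non-degenerate minimum.

\begin{rmk}
We do not treat inertia, which changes the final stage of rupture \cite{VLW}. Nor do we treat large
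values of $\Gamma$ and $\lambda$, or perturbations depending on a third coordinate. As in
\cite{ZL,MMS,PMN}, the law $h^{-3}$ is kept down to zero thickness.
\end{rmk}

\section{Uniform bounds and consequences}\label{s:bounds}

\subsection{Dynamics of the neck}

In this subsection, $h\in C^1([0,t_1];C^3(\T))$ is any positive function of $(t,s)$ with $h(0)=r$ and
$\int{\rm d}s/h=2\pi$. We suppose that, at each time, it has a unique minimum point $s_0$, which is
non-degenerate. We use the time $\tau=\int_0^th_0^{-3}$, and a dot stands for $\p_\tau$. Set
$\psi=h_0/h$, and define $\vt(\tau)$ and $F(\tau,s)$ by
\begin{equation}\label{ode}
\dot h_0=(\vt-1)\,h_0\,,\qquad\qquad\dot h=h_0\,(\vt-\psi^2+F)\,.
\end{equation}
Thus $F(\tau,s_0)=0$. Let $\av{\cdot}$ be the mean for the probability measure proportional to
$h^{-2}{\rm d}s$. Conservation of length reads
\begin{equation}\label{len}
\vt=\av{\psi^2}-\av F\,.
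\end{equation}
For a constant $\rho\in\,]0,1/2]$, we introduce
\[
\s_0=\rho\,\Big(\frac{h_0}{r(0)}\Big)^{1/2}e^{-\tau},\quad d={\rm dist}(s,s_0),\quad\s=\s_0+d,\quad
I(\tau)=\{d\leq\s_0\},\quad K=\frac{e^{-2\tau}h_{ss}}{r''(0)}\,.
\]
The interval $I$ is the neck. Its width obeys $\dot\s_0/\s_0=-(3-\vt)/2$.

\begin{prop}\label{p:neck}
There exist $\rho,\epsilon,q>0$, depending only on $r$, with the following property. Assume that, for
some $\vk\in\,]0,1]$,
\begin{equation}\label{H}
\s\,|F_s|+\s^2|F_{ss}|\leq\epsilon\,\vk\,\s^\vk\qquad\mbox{on }[0,t_1]\times\T\,.
\end{equation}
Then, with constants independent of $\vk$ and $t_1$:
\begin{enumerate}[(i)]
\item $c\leq\vt\leq1-c$ and $|\dot s_0|\leq|\dot\s_0|/2$; moreover $1/2\leq K\leq2$ on $I$, and
$\psi\leq1-c$ outside $I$;
\item $|h_s|\lesssim h/\s$, and $h\simeq1$ at the antipode of $s_0$;
\item at each time, if $\s(s)\leq\s(\tilde s)$, then
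\[
\Big(\frac{\s(\tilde s)}{\s(s)}\Big)^{\frac12+q}\lesssim\frac{h(\tilde s)}{h(s)}
\lesssim\Big(\frac{\s(\tilde s)}{\s(s)}\Big)^{\frac23-q}.
\]
\end{enumerate}
\end{prop}

\begin{proof}
Integrating \eqref{H} from $s_0$ gives $|F|\leq\epsilon\s^\vk$. As long as $\s_0\leq\rho$, we thus have
$|F|\leq4\epsilon$ and $-4\epsilon\leq\vt\leq1+4\epsilon$, hence $1/2\leq-\dot\s_0/\s_0\leq2$. So these
bounds hold at all times. From \eqref{ode},
\begin{equation}\label{ders}
\dot h_s=2\psi^3h_s+h_0F_s\,,\qquad\quad
\dot h_{ss}=2\psi^3h_{ss}-6\psi^3h_s^2/h+h_0F_{ss}\,.
\end{equation}

\emph{Step 1: inside the neck.} Put $B=r''(0)/r(0)$, so that $h_{ss}=KB\rho^2h_0/\s_0^2$. Suppose that
$1/2\leq K\leq2$ on $I$ up to time $\tau$. Then, on $I$,
\begin{equation}\label{core}
\frac{B\rho^2d^2}{4\s_0^2}\leq\frac h{h_0}-1\leq\frac{B\rho^2d^2}{\s_0^2}\,,\qquad\quad
|h_s|\leq\frac{2B\rho^2h_0\,d}{\s_0^2}\,.
\end{equation}
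Also $\dot s_0=-h_0F_s/h_{ss}$ at $s_0$, whence $|\dot s_0|\leq C_\rho\,\epsilon\vk\s_0^{1+\vk}$. For
small $\epsilon$ this is at most $|\dot\s_0|/2$, so the intervals $I(\tau)$ decrease.

By \eqref{ders} and \eqref{core}, $|\dot K|\leq36B\rho^2d/\s_0+C_\rho\,\epsilon\vk\s_0^\vk$ on $I$.
Moreover $\p_\tau(d/\s_0)\geq d/(2\s_0)-|\dot s_0|/\s_0$. Hence, for $\tau'\leq\tau$ and
$s\in I(\tau)$,
\begin{equation}\label{K}
|K(\tau,s)-K(\tau',s)|\leq72B\rho^2\,\frac{d(\tau,s)}{\s_0(\tau)}+C_\rho\,\epsilon\,\s_0(\tau')^\vk.
\end{equation}
Since $K(0,\cdot)=1+O(\rho)$ on $I(0)$, choosing first $\rho$ and then $\epsilon$ small gives
$3/4\leq K\leq3/2$. By continuity, the bounds of this step hold up to $t_1$. From now on $\rho$ is
fixed.

\emph{Step 2: the neck thins.} Choose $c_*\in\,]0,1/2]$ such that $\psi\leq1-c_*$ initially outside
$I(0)$ and, by \eqref{core}, at all times on $\{\s_0/2\leq d\leq\s_0\}$. We have
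\begin{equation}\label{psi}
\dot\psi=-\psi(1-\psi)(1+\psi+\psi^2-\vt)-\psi^2F\,,
\end{equation}
which is negative at $\psi=1-c_*$ if $\epsilon$ is small. Thus $\psi\leq1-c_*$ on $\{d\geq\s_0/2\}$.
This set has probability at least $c$, because $\psi\simeq1$ on $I$. By \eqref{len}, $\vt\leq1-c$, and
$h_0$ decays exponentially in $\tau$.

\emph{Step 3: outside the neck.} Let $\tau_s$ be the time at which $s$ leaves $I$, with $\tau_s=0$ if
$s\notin I(0)$. Set $\hat\tau=\min(\tau,\tau_s)$. After $\tau_s$, we have $|\dot h|\lesssim h_0$ and
$\p_\tau(h-h_0)=h_0(1-\psi^2+F)\geq0$. Also $\int_{\tau_s}^\tau h_0\lesssim h_0(\tau_s)$, and $s_0$
moves by at most $\s_0(\tau_s)/2$. Therefore
\begin{equation}\label{frozen}
h(\tau,s)\simeq h_0(\hat\tau)\,,\qquad\qquad\s(\tau,s)\simeq\s_0(\hat\tau)\,.
\end{equation}
In particular $\int_{\tau_s}^\tau\psi\lesssim1$ and $\int_{\tau_s}^\tau h_0|F_s|\lesssim h/\s$, so (ii)
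follows from \eqref{ders} and \eqref{core}. We also get $\psi\lesssim(\s_0/\s)^{p_0}$ for some
$p_0>0$.

\emph{Step 4: the neck becomes slender.} Put $\Lambda_0=\int h^{-2}{\rm d}s$ and
$N=h_0^2\Lambda_0/\s_0$. By \eqref{core}, $N\geq c$. From \eqref{ode},
\begin{equation}\label{N}
\frac{\dot\Lambda_0}{\Lambda_0}=2\av{\psi^3}-2\vt\av\psi-2\av{\psi F}\,,\qquad\quad
\frac{\dot N}N=-\frac12+\frac32\vt+\frac{\dot\Lambda_0}{\Lambda_0}\,.
\end{equation}
So $\dot N/N\leq-\frac12+\frac72\av{\psi^2}+O(\epsilon)$. Splitting at $d=\varrho\,\s_0$ gives
$\av{\psi^2}\leq2\varrho/N+C\varrho^{-2p_0}$ for all $\varrho\geq1$. Thus $N$ decreases whenever it is
large, and $N\leq C$.

It follows that $\{d\leq\varrho\,\s_0\}$ has probability at least $c\varrho$ for $\varrho\leq1$. By
\eqref{core}, $\psi\geq1-c_*/2$ with probability at least $c$. Together with Step 2, this yields
$\av{\psi^2}\geq c$ and $\av{\psi^3}-\av\psi\av{\psi^2}\geq c$. For $\epsilon$ small we conclude that
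$\vt\geq c$ and $\dot\Lambda_0/\Lambda_0\geq c$.

Finally, $h_0^2/\s_0\simeq1/\Lambda_0$, while $\p_\tau\log(h_0^3/\s_0^2)=2\vt$. This gives the two
inequalities of (iii) for the values of $(h_0,\s_0)$ at any two times. We conclude by \eqref{frozen}.
\end{proof}

\subsection{Vertical averages}

We now fix a time and study the flow attached to a smooth profile $h$. As in \cite{BF}, we integrate
the horizontal momentum equation across the film. With $\eta=h_x$ and $J=(1+\eta^2)^{-3/2}$, the
boundary conditions give
\begin{equation}\label{T}
\p_xT=-\alpha\,u_1(x,0)\,,\qquad\mbox{where}\qquad
T=\frac1{3h^2}+\gamma\,(1-J^{1/3})-\int_0^h\Sigma_{11}\dd z\,.
\end{equation}

Next we measure both coordinates by the local thickness, setting $y=z/h$ and
${\rm d}\xi={\rm d}x/h$. The period in $\xi$ is $\Lambda=\Lambda_0/\delta$, and
$\p_\xi=\delta h^2\p_s$. A prime or a superscript $(j)$ denotes $\xi$-derivatives. We write
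$g_j=(\log h)^{(j)}$, so that $\eta=g_1$. The unknown $X=(U,a,P)$ is defined by
\[
h_0^2\,u=\bar U(\xi)\,e_1+U,\qquad\int_0^1U_1\dd y=0,\qquad a=\bar U',\qquad P=h_0^2\,h\,p\,.
\]
We also set $\theta=h_0^2T$ and $\kappa=\gamma h_0^2$. Then \eqref{reg} with $\nu=0$, and \eqref{T},
become
\begin{equation}\label{theta}
\dot h=-h_0\,a\,,\qquad\qquad\theta'=-\alpha h\,(\bar U+U_{1|y=0})\,.
\end{equation}

Let $\mc X$ be the space of triples $Y=(V,b,Q)$ on $(\R/\Lambda\mathbb Z)\times\,]0,1[$ such that
$V\in H^1$, $V_{2|y=0}=0$, $\int_0^1V_1\dd y=0$, $b=b(\xi)\in L^2$ and $Q\in L^2$. We set
\[
|Y|^2(\xi)=b^2+\int_0^1\big(|V|^2+|\nabla V|^2+Q^2\big)\dd y\,,
\]
and $\|\cdot\|$ denotes the norm of $L^2({\rm d}\xi)$. The traces $\mathsf tV=(V_{|y=1},V_{1|y=0})$ and
$\mathsf nV=(V_2-\eta V_1)_{|y=1}$ are pointwise $O(|Y|)$ if $|\eta|\leq1$. Define
\[
\nabla_\eta=(\p_\xi-\eta y\p_y,\,\p_y),\qquad
\mc DY={\rm sym}\nabla_\eta V+b\,e_1\otimes e_1,\qquad S=\tfrac12\mc DX-PI,
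\]
\[
\mathfrak a[X,Y]=\int_0^1\big(\tfrac12\mc DX:\mc DY-P\tr\mc DY-Q\tr\mc DX\big)\dd y,\qquad
\mc A(X,Y)=\int\mathfrak a[X,Y]\dd\xi\,.
\]
The form $\mathfrak a$ is symmetric, and is a polynomial of degree two in $\eta$. Test the Stokes
system with $V$, and multiply the definition of $T$ by $b$. We obtain
$\mc A(X,Y)=\int(\mc F_v+\kappa\mc F_c)[Y]\dd\xi$ for all $Y\in\mc X$, where the van der Waals and
capillary loads are
\begin{equation}\label{loads}
\mc F_v[Y]=-\tfrac23\psi^2\,\mathsf nV+\big(\tfrac13\psi^2-\theta\big)b+\theta'\,V_{1|y=0}\,,\qquad
\mc F_c[Y]=J\eta'\,\mathsf nV+(1-J^{1/3})\,b\,.
\end{equation}

Averaging $\tr\mc DX=0$ in $y$ gives $a=-\mathsf nU$. The test triples
$Y=\big((0,y\varphi),-\varphi,0\big)$, with $\varphi=\varphi(\xi)$, give the exact averaged equation
\begin{equation}\label{avg}
a=\psi^2-\theta+\kappa\,(1-J^{1/3}-J\eta')+\eta\,U_{1|y=1}-(\p_\xi+\eta)\int_0^1y\,S_{12}\dd y\,.
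\end{equation}

The next lemma plays the role of the Poincar\'e inequality in \cite{BF}. A \emph{load} $\mc F$ is a
family, indexed by $\xi$, of linear forms such that $|\mc F[Y]|\leq|\mc F|(\xi)\,|Y|(\xi)$.

\begin{lemma}\label{l:ell}
There are absolute constants $\eta_0,c_1,C>0$ such that the following holds if $\Lambda\geq1$,
$|\eta|+|\eta'|\leq\eta_0$, and $\om(\xi)>0$ is a Lipschitz weight with $|\om'|\leq\eta_0\om$.
\begin{enumerate}[(i)]
\item The problem $\mc A(X,Y)=\int\mc F[Y]$ for all $Y\in\mc X$ has a unique solution, and
$\|\om X\|\leq C\|\om\mc F\|$.
\item If the right-hand side is $\int(\mc F[Y]+\varphi'\cdot\mathsf tV)$, then
$\|\om\,\mathsf tU\|\leq C\|\om\mc F\|+C\|\om\varphi\|$.
\item If it is $\int(\mc F[Y]+f\,\mathsf nV)$, then
$c_1\|\om X\|^2\leq\int\om^2f\,\mathsf nU+C\|\om\mc F\|^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take first $\eta=0$, and cut the strip into rectangles of length between $1$ and $2$. On each of them,
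apply Korn's inequality to $V+(\int^\xi b)\,e_1$. The only rigid motions tangent to the wall are
horizontal translations, so $\|(V,b,0)\|\leq C\|\mc DY\|_{L^2}$.

Given $Q\in L^2$, let $b=\int_0^1Q\dd y$. On each rectangle, Bogovski\u\i's theorem
\cite[Chapter III]{Ga} provides $V\in H^1_0$ with $\dv V=Q-b$ and $\|V\|_{H^1}\leq C\|Q\|_{L^2}$. This
field satisfies $\int_0^1V_1\dd y=0$. Coercivity and the inf-sup condition thus hold, and $\mc A$
defines an isomorphism $\mc X\to\mc X^*$, uniformly in $\Lambda$. In the general case, the form
$\mc A(\om^{-1}X,\om Y)$ differs from this one by $O(\eta_0)$. This proves (i).

For (ii), we may assume $\mc F=0$ by (i). After mollifying $\log\om$ at unit scale, we may also assume
$|(\log\om)''|\leq C$. Let $\mc K_\om$ map a boundary force $f$ to $\mathsf tU$, where
$\mc A(\om^{-1}X,\om Y)=\int f\cdot\mathsf tV$. By the trace theorem,
$\mc K_\om:H^{-1/2}\to H^{1/2}$. Differentiating once in $\xi$ gives $\mc K_\om:H^{1/2}\to H^{3/2}$.
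By symmetry $\mc K_\om^*=\mc K_{1/\om}$, so duality and interpolation yield
$\mc K_\om:H^{-1}\to L^2$. We apply this to $f=\om\varphi'$.

For (iii), test with $\om(V,b,0)$, where $(V,b)$ is built as above from $Q=\om P$. As $\mathsf nV=0$,
we get $\|\om P\|\leq C\|\om(U,a,0)\|+C\|\om\mc F\|$. Then test with $\om^2(U,a,-P)$ and use Korn's
inequality.
\end{proof}

By linearity we split $X=X_v+\kappa X_c$, according to the loads \eqref{loads}. Each piece satisfies
$\tr\mc DX=0$, hence $a=-\mathsf nU$.

\subsection{Bounds on the flow}\label{ss:flow}

Assume \eqref{hyp}, and let $h$ be a smooth profile satisfying (ii) and (iii) of Proposition
\ref{p:neck}. We introduce
\[
\vs=(\sqrt{\s_0}+\sqrt\s\,)^2\simeq\s,\qquad\ell=\frac{\delta h^2}{\vs}\,,\qquad
\zeta=(\veps\,\vs^q)^{1/4},\qquad\mu=\frac\ell\zeta\,.
\]
The function $\ell$ is the local aspect ratio of the film. The logarithmic $\xi$-derivatives of
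$h,\vs,\ell,\zeta,\mu$ are $O(\ell)$, and $\Lambda\gtrsim1/\ell$. Since
$\s^{2/3-q}\lesssim h\lesssim\s^{1/2+q}$, we have
\begin{equation}\label{small}
|\eta|\lesssim\ell,\qquad\ell+\kappa\ell^2+\frac{\alpha h}{\ell^2}\lesssim\zeta^4,\qquad
\mu\lesssim\zeta^3,\qquad\kappa\mu^2\lesssim\zeta^2,\qquad\zeta\lesssim\veps^{1/4}.
\end{equation}
The quotient $\alpha h/\ell^2$ is the local version of the friction ratio of \cite{BF}. We define the
energy, the capillary dissipation and a remainder by
\[
\mc E=\int\zeta^{-2}\mu^{1-2n}J\,g_n^2\dd\xi,\qquad D=\sqrt\kappa\,|X_c^{(n-1)}|,\qquad
\mc R=\zeta\,\big(\zeta\mu^n+|g_n|+D\big).
\]

We write $f=\mc O(m)$ if $\|\om f\|\leq C_n\|\om m\|$ for all weights with $|\om'|\leq c_n\om$. Such a
relation may be multiplied by powers of $\zeta$ and $\mu$. If $m$ is itself a product of such powers,
exponential weights show that the relation is equivalent to
$\|f\|_{L^2(\xi,\xi+1)}\leq C_n\,m(\xi)$ for all $\xi$.

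\begin{prop}\label{p:flow}
If $\mc E\leq1$, then $|g_j|\leq C_n\zeta\mu^j$ for $1\leq j\leq n-1$. Moreover:
\begin{enumerate}[(i)]
\item $|X|+|X_v|+|\theta|\leq C$, $\ |\bar U|\leq C/\ell$, $\ |\theta'|\leq C\zeta^4\ell$, and
$|\theta''|\leq C_n\zeta^4\ell^2$;
\item $|X^{(j)}|+|X_v^{(j)}|\leq C_n\zeta\mu^j$ for $1\leq j\leq n-4$, and
$|X_c^{(j)}|\leq C_n\zeta\mu^{j+2}$ for $0\leq j\leq n-4$;
\item $\zeta\mu^{n-j}\big(|X^{(j)}|+|X_v^{(j)}|\big)=\mc O(\mc R)$ for $1\leq j\leq n-1$, and
$\theta^{(n)}=\mc O(\mc R)$;
\item $\mu^{n-2-j}X_c^{(j)}=\mc O(\zeta\mu^n+|g_n|)$ for $0\leq j\leq n-2$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: the profile.} On an interval of length $1/\mu$, the weights are comparable to constants.
Rescale it to unit length. Then $\eta/(\zeta\mu)$ is bounded, and its derivative of order $n-1$ is
bounded in $L^2$ because $\mc E\leq1$. Interpolation gives the bounds on the $g_j$. In particular,
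Lemma \ref{l:ell} applies.

\emph{Step 2: the size of the flow.} The constants of this step do not depend on $n$. Let
$\Theta=1+\sup|\theta|+\sup_\xi\|\theta'\|_{L^2(\xi,\xi+1)}$. By Lemma \ref{l:ell}(i), $X$ and $X_v$
are $O(\Theta)$ in $L^2$ of each unit interval.

By Proposition \ref{p:neck}(iii), the arc joining a point $s$ to the antipode $s^\dagger$ of $s_0$,
without crossing $s_0$, has $\xi$-length $\int{\rm d}s/(\vs\ell)\lesssim1/\ell(s)$. Since $\bar U'=a$,
we get $|\bar U(s)-\bar U(s^\dagger)|\lesssim\Theta/\ell(s)$. Condition \eqref{norm} then gives
\[
|\bar U(s^\dagger)|\lesssim\Theta\int\frac{{\rm d}s}{h\ell}
\lesssim\frac\Theta\delta\int\s^{3q-1}\dd s\lesssim\frac\Theta\delta\,.
\]
Thus $|\bar U|\lesssim\Theta/\ell$. By \eqref{theta} and \eqref{small}, $\theta'$ is
$O(\Theta\zeta^4\ell)$ in $L^2$ of unit intervals. As $\int\zeta^4\ell\dd\xi\lesssim\veps$, the
oscillation of $\theta$ is $O(\veps\Theta)$.

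Finally, $a$ and $J\eta'$ have zero mean in $\xi$, so the mean of \eqref{avg} gives
$\av\theta=\av{\psi^2}+O(\veps\Theta)$. Hence $\Theta\leq2+C\veps\Theta$, and $\Theta\leq3$.

\emph{Step 3: derivatives.} If $X$ corresponds to the load $\mc F$, then $X^{(j)}$ corresponds to
\begin{equation}\label{diff}
\mc F^{(j)}-\sum_{i=1}^j\binom ji\,\mathfrak a^{(i)}[X^{(j-i)},\cdot\,]\,,
\end{equation}
where derivatives act on the coefficients. For $1\leq i\leq n-1$ we have
$|\mathfrak a^{(i)}|\leq C_n(|g_{i+1}|+\zeta\mu^{i+1})$. For $j\leq n-2$ we have
$|\mc F_c^{(j)}|\leq C_n(|g_{j+2}|+\zeta\mu^{j+2})$. By induction, Lemma \ref{l:ell}(i) yields (iv),
without the term $|g_n|$ when $j\leq n-3$.

Put $\mc R_j=\zeta\mu^n$ for $j\leq n-3$, and $\mc R_j=\zeta(\mu^n+|g_n|+D)$ for $j=n-2,\,n-1$. We
claim that
\begin{equation}\label{claim}
\mu^{n-j}\big(|X^{(j)}|+|X_v^{(j)}|\big)=\mc O(\mc R_j)\qquad\mbox{for }1\leq j\leq n-1\,.
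\end{equation}
By (iv) and \eqref{small}, the part $\kappa X_c$ obeys this bound. For $X_v$ we use, for
$1\leq j\leq n-1$,
\begin{align}
|\mc F_v^{(j)}|&\leq C_n\big(\zeta\mu^j+|g_{j+1}|+|\theta^{(j)}|+|\theta^{(j+1)}|\big),\notag\\
|\theta^{(j+1)}|&\leq C_n\,\zeta^4\ell^2\Big(\mu^{j-1}+\sum_{i=0}^{j-1}\mu^{j-1-i}|X^{(i)}|
+|X^{(j)}|\Big).\label{thj}
\end{align}
The second bound comes from \eqref{theta} and Step 2. We insert both in \eqref{diff} and argue by
induction on $j$. The term $\zeta^4\ell^2|X_v^{(j)}|$ is absorbed by the left-hand side. For $j=n-1$,
the product $|g_n|\,|X_v|$ is handled by the pointwise bound $|X_v|\leq C$, which follows from Step 2
and the case $j=1$. This proves \eqref{claim}.

Item (iii) follows from \eqref{claim} and \eqref{thj}. Items (i) and (ii) follow by the Sobolev
inequality on unit intervals, together with \eqref{theta} and \eqref{thj}.
\end{proof}

\begin{lemma}\label{l:F}
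Under the same assumptions, $f=\psi^2-a$ satisfies $\s|f_s|+\s^2|f_{ss}|\leq C_n\zeta$.
\end{lemma}

\begin{proof}
By \eqref{avg} and Proposition \ref{p:flow}, for $j=1,2$ we have
\[
|f^{(j)}|\leq C_n\big(\zeta^4\ell^j+\zeta\mu^{j+1}+\kappa\zeta\mu^{j+2}\big).
\]
By \eqref{small} this is at most $C_n\zeta\ell^j$. It remains to use $\vs\,\p_s=\ell^{-1}\p_\xi$ and
$|\eta|\lesssim\ell$.
\end{proof}

\section{Proof of Theorems \ref{th:1} and \ref{th:3}}\label{s:proof}

\subsection{The highest derivative}

We keep the assumptions of Proposition \ref{p:flow}. From now on the weight is
$\om=(\psi\,\zeta^{-2}\mu^{1-2n})^{1/2}$, which satisfies $|\om'|\leq C_n\mu\,\om$. The essential point
in the next statement is that $C$ depends neither on $n$ nor on $\kappa$.

\begin{prop}\label{p:top}
One has
\[
-\int\om^2J\,g_n\,a^{(n)}\dd\xi+\frac{c_1}2\,\|\om D\|^2\leq C\,\|\om g_n\|^2+C_n\|\om\mc R\|^2.
\]
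\end{prop}

\begin{proof}
\emph{Step 1: the capillary part.} By \eqref{diff} and Proposition \ref{p:flow}(ii) and (iv), the load
of $X_c^{(n-1)}$ is $Jg_{n+1}\mathsf nV$ plus a term which is $\mc O(\mu|g_n|+\zeta\mu^{n+1})$.
Lemma \ref{l:ell}(iii) gives
\[
c_1\|\om X_c^{(n-1)}\|^2\leq\int\om^2Jg_{n+1}\,\mathsf nU_c^{(n-1)}
+C_n\big\|\om\mu\,(|g_n|+\zeta\mu^n)\big\|^2.
\]
Differentiating $a_c=-\mathsf nU_c$, we find, on $y=1$,
\[
\mathsf nU_c^{(n-1)}=-a_c^{(n-1)}+g_nU_{c,1}+\mc S,\qquad
\mc S=\sum_{i=1}^{n-2}\binom{n-1}{i}g_{i+1}\,U_{c,1}^{(n-1-i)}\,.
\]
We integrate each of the three terms by parts, writing $g_{n+1}g_n=(g_n^2)'/2$ in the second one. The
first produces $\int\om^2Jg_na_c^{(n)}$. All the other contributions are at most
\[
C_n\,\|\om\mu g_n\|\,\Big(\|\om X_c^{(n-1)}\|+\big\|\om\mu\,(|g_n|+\zeta\mu^n)\big\|\Big).
\]
Multiply by $\kappa$, and use Young's inequality and $\kappa\mu^2\lesssim\zeta^2$. We obtain
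\begin{equation}\label{cap}
-\kappa\int\om^2Jg_n\,a_c^{(n)}+\frac{c_1}2\,\|\om D\|^2\leq C_n\|\om\mc R\|^2.
\end{equation}

\emph{Step 2: vertical regularity.} In Steps 2 and 3, $U$, $P$ and $S$ refer to $X_v$. Write a
compactly supported field in the strip as $V+\bar v(\xi)e_1$, with $\int_0^1V_1\dd y=0$. Then
$\mc F_v[(V,\bar v',0)]=\big((\frac13\psi^2-\theta)\bar v\big)'$, whose integral vanishes. Hence
\[
\p_\xi(Se_1)-\eta\,\p_y(y\,Se_1)+\p_y(Se_2)=0,\qquad\qquad\tr\mc DX_v=0\,.
\]
As $\eta$ is small, these equations express $\p_y^2U$ and $\p_yP$ in terms of $X_v$ and $X_v'$. By
Proposition \ref{p:flow}(i) and (ii), the functions $\p_y^2U$, $\p_yS$ and $\p_yS'$ are therefore
bounded in $L^\infty_\xi(L^2_y)$, independently of $n$.

\emph{Step 3: the van der Waals part.} We apply \eqref{diff} with $j=n$. By Proposition
\ref{p:flow}(ii) and (iii), the sum there is $\mc O(\mc R)$, apart from the single term
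\begin{equation}\label{bad}
-g_{n+1}\,\p_\eta\mathfrak a[X_v,Y]=g_{n+1}\int_0^1\Big(\tfrac12(y\p_yU\otimes e_1):\mc DY
-Q\,y\p_yU_1+Se_1\cdot y\p_yV\Big)\dd y\,.
\end{equation}
Let $\mathsf u=U_{1|y=1}$, and define
\[
\tilde X=\big(g_n\,(y\p_yU-\mathsf u\,e_1),\ (g_n\mathsf u)',\ 0\big)\in\mc X\,.
\]
Then $\mc D\tilde X={\rm sym}\nabla_\eta(g_n\,y\p_yU)$. So subtracting $\tilde X$ from $X_v^{(n)}$
removes the first two terms of \eqref{bad}, up to a load of size $C|g_n|$, by Step 2. For the third
term we write
\[
\int_0^1Se_1\cdot y\p_yV\dd y=(Se_1\cdot V)_{|y=1}-\int_0^1\p_y(y\,Se_1)\cdot V\dd y\,.
\]
In the bulk part, one integration by parts in $\xi$ turns $g_{n+1}$ into $g_n$. In the boundary part we
use $g_{n+1}Se_1=(g_nSe_1)'-g_nS'e_1$. Thus this term has the form
$\mc F[Y]+\varphi'\cdot\mathsf tV$, with $|\mc F|+|\varphi|\leq C|g_n|$.

Since $\psi^2\eta=-(\psi^2)'/2$, the load $\mc F_v^{(n)}$ has the same form, with
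\[
|\mc F|+|\varphi|\lesssim|(\psi^2)^{(n)}|+|\theta^{(n)}|\leq2|g_n|+\mc O(\mc R)\,.
\]
We apply Lemma \ref{l:ell}(ii) to $X_v^{(n)}-\tilde X$. The traces of $\tilde X$ are $O(|g_n|)$, so
\[
\|\om\,\mathsf nU^{(n)}\|\leq C\|\om g_n\|+C_n\|\om\mc R\|\,.
\]
Now $-a_v^{(n)}=\mathsf nU^{(n)}-g_{n+1}\mathsf u+\mc O(\mc R)$. The transport term contributes
\[
-\int\om^2Jg_ng_{n+1}\mathsf u=\frac12\int(\om^2J\mathsf u)'g_n^2\leq C_n\int\mu\,\om^2g_n^2\,.
\]
Hence $-\int\om^2Jg_na_v^{(n)}\leq C\|\om g_n\|^2+C_n\|\om\mc R\|^2$. Adding \eqref{cap} completes the
proof.
\end{proof}

\subsection{Closing the estimates}

\begin{prop}\label{p:boot}
Set $\vk=q/4$. There exist $n$ and $\veps$, depending only on $R$, with the following property. Assume
\eqref{hyp} and let $0<m<r(0)$. If $\nu>0$ is small enough, the solution of \eqref{reg} exists until
$h_0$ reaches the value $m$. Up to that time it has a unique non-degenerate minimum, and satisfies
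\eqref{H} and $\mc E\leq1$.
\end{prop}

\begin{proof}
At $t=0$ we have $h\simeq\s\simeq1$, so Subsection \ref{ss:flow} applies, and
$\mc E(0)\leq C_n\veps^{(2n-3)/4}$. Consider a time interval on which $h_0\geq m$ and the stated
properties hold. There $\tau$ is bounded in terms of $m$. So are $1/\s_0$ and $\|h\|_{H^n(\T)}$, for
fixed $\delta$ and $\veps$. We show that both inequalities improve, and that they hold strictly at
$t=0$.

By \eqref{ode} and \eqref{reg}, $F=\psi^2-a-\vt+\nu h_0^2(h_{ss}-2h_s^2/h)$. Lemma \ref{l:F} bounds the
left-hand side of \eqref{H} by $C_n\veps^{1/4}\s^{\vk}$, plus a term which tends to $0$ with $\nu$.
Thus \eqref{H} holds with $\epsilon/2$ when $\veps$ and $\nu$ are small, initially and on the whole
interval.

For the energy, leave aside for a moment the terms containing $\nu$. With
$\mathfrak g=\p_\tau\log h=-\psi a$, we have $[\p_\tau,\p_\xi]=2\mathfrak g\,\p_\xi$. Hence
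\[
\dot g_n=\mathfrak g^{(n)}+2n\,\mathfrak g\,g_n+2\sum_{j=1}^{n-1}\binom{n}{j+1}\mathfrak g^{(j)}g_{n-j}
=2n\,\mathfrak g\,g_n+\psi\big(-a^{(n)}+a\,g_n+\mc O(\mc R)\big),
\]
by Proposition \ref{p:flow}. Likewise $|\dot J|\leq C_n\mu\psi$. In the variable $s$,
\[
\mc E=\int_\T\zeta^{2n-3}\,\vs^{2n-1}\,(\delta h^2)^{-2n}J\,g_n^2\dd s\,.
\]
The derivative of $h^{-4n}$ cancels the contribution of $2n\,\mathfrak g\,g_n$. Moreover,
$\dot\s\leq0$ by Proposition \ref{p:neck}(i), so item (iii) of that proposition gives
\begin{equation}\label{damp}
-\dot\vs/\vs\gtrsim(\s_0/\s)^{1/2}\gtrsim\psi\,.
\end{equation}
In particular $\zeta$ decreases in time. With Proposition \ref{p:top}, we arrive at
\[
\dot{\mc E}+c_1\|\om D\|^2\leq(C-c\,n)\,\|\om g_n\|^2+C_n\|\om\mc R\|^2.
\]
We fix $n$ such that $c\,n\geq C+1$. For small $\veps$, the parts $\zeta|g_n|$ and $\zeta D$ of $\mc R$
are absorbed. Using \eqref{damp} once more, we get
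\[
\mc E(\tau)-\mc E(0)\leq C_n\int_0^\tau\!\!\int_\T\frac{\psi\,\zeta}{\vs}\dd s\dd\tau'
\leq C_n\,\veps^{1/4}\int_\T\vs(\tau,s)^{\frac q4-1}\dd s\leq C_n\,\veps^{1/4}.
\]

The viscous term adds $\nu h_0^3(\delta h^2)^{-2}g_{n+2}$ to $\dot g_n$. Its other contributions to
$\dot g_n$ are at most $\nu C'(1+|g_n|+|g_{n+1}|)$, with $C'$ independent of $\nu$, and it changes the
logarithmic derivatives of $h$ and $J$ by $O(\nu C')$. After one integration by parts, the total
contribution to $\dot{\mc E}$ is at most $\nu C''(1+\mc E)$. So $\mc E\leq1/2$ when $\veps$ and $\nu$
are small.

By Proposition \ref{p:neck}(i), the minimum stays unique and non-degenerate, with quantitative bounds.
Lemma \ref{l:reg} and a continuity argument extend the interval as long as $h_0>m$. Since
$\p_th_0^3=3(\vt-1)\leq-c$, the value $m$ is reached at a time $t\leq C$.
\end{proof}

\subsection{Passage to the limit}

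\begin{proof}[Proof of Theorem \ref{th:1}]
For fixed $m$, the solutions of Proposition \ref{p:boot} are bounded in $H^n$ and Lipschitz in time
with values in $C^0$, uniformly in $\nu$. A subsequence converges in $C_t(C^{n-1}_s)$ to a classical
solution of \eqref{sys}, defined until $h_0=m$. It inherits \eqref{H} and the pointwise bounds of
Section \ref{s:bounds}.

By Proposition \ref{p:uniq}, these solutions extend one another as $m\to0$. We obtain a solution on
$[0,t_*[$ with $h_0\to0$, and (a) follows from $\p_th_0^3=3(\vt-1)$. For (b), we use
$|h_x|\lesssim\ell\lesssim\delta\s^{2q}\lesssim\delta h^{3q}$.

For (c), note that $|\dot h|\lesssim h_0$, and that the position of the label $s$ satisfies
$|\dot x|=h_0|\bar U|\lesssim\s_0/(\delta h_0)\lesssim\s_0^{1/3}/\delta$. Both are integrable in
$\tau$, so $h(t,s)$ and $x(t,s)$ converge uniformly as $t\to t_*$. Also $s_0$ tends to some $s_*$, and
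the limit of $h(t,s)$ vanishes only at $s_*$, because $h\gtrsim\s^{2/3}$. Together with (b), this gives
(c).
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:3}]
Here $\veps$ is fixed, so $\mu\simeq\delta$ while $h_0\geq m$, with constants depending on $m$.
Proposition \ref{p:flow} and \eqref{thj} then bound $h$, $\p_th$, $v=\delta\bar u$ and $T$ in $C^{n-5}$,
as functions of $\chi$, uniformly in $\delta$. The last two terms of \eqref{avg} are $O(\delta)$.

Extract a subsequence along which $h$ and the rupture times converge. By \eqref{avg}, \eqref{theta} and
\eqref{norm}, at each time any limit of $(v,T)$ satisfies
\[
hv_\chi=h^{-2}-T+\Gamma\big(\tfrac12h_\chi^2-hh_{\chi\chi}\big),\qquad T_\chi=-\lambda v,\qquad
\int v\dd\chi=0\,.
\]
This linear problem has a unique solution, as one sees by multiplying its homogeneous version by
$v_\chi$. Hence $v$ and $\p_th$ converge locally uniformly in time, along with their derivatives up to
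order three. Differentiating in $\chi$ gives \eqref{lub}.

Property (a), condition \eqref{H} and the bound on $\delta\bar U$ pass to the limit, and (c) follows as
above. The proof of Theorem \ref{th:2} below uses only the assumptions of Proposition \ref{p:neck}, so
it applies to the limit too.
\end{proof}

\section{Proof of Theorem \ref{th:2}}\label{s:ss}

Let $h$ satisfy the assumptions of Proposition \ref{p:neck} for all $\tau\geq0$.

\subsection{Reduction to entire solutions}

In \eqref{K}, take $s=s_0(\tau)+\s_0(\tau)\tilde w$ with $|\tilde w|\leq1$. Let first $\tau\to\infty$,
and then $\tau'\to\infty$. We find that $K(\tau,s_0)$ has a limit $K_\infty\in[1/2,2]$, and that
$\limsup|K(\tau,s)-K_\infty|\leq C|\tilde w|$. We now regard $\psi$ as a function of
\[
w=k_0\,\frac{s-s_0}{\s_0}\,,\qquad k_0^2=\tfrac32B\rho^2K_\infty,\qquad\mbox{and set}\qquad
M_k=\frac12\int\psi^k\dd w\,.
\]
It is locally Lipschitz in $(\tau,w)$, uniformly in $\tau$. By Proposition \ref{p:neck}(iii),
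\begin{equation}\label{tail}
(1+|w|)^{-2/3}\lesssim\psi\lesssim(1+|w|)^{-\frac12-q}.
\end{equation}
In addition, $\dot s_0/\s_0$ and $\av{|F|}$ tend to $0$, and so does $F$, locally uniformly in $w$.

Hence, by \eqref{len}, \eqref{psi} and \eqref{N}, each sequence of time translates tending to infinity
has a subsequence converging to an \emph{entire solution}. By this we mean a continuous pair
$(\vt,\psi)$, defined for $\tau,w\in\R$, with $0<\vt<1$, $0<\psi\leq1$ and $M_2$ bounded, such that
\begin{gather}
\dot\psi=-\psi(1-\psi)(1+\psi+\psi^2-\vt)\qquad\mbox{along}\qquad\dot w=\tfrac12(3-\vt)\,w\,,
\label{e1}\\
(\psi^{-3}-1)/w^2\longrightarrow1\qquad\mbox{as }w\to0,\mbox{ uniformly in }\tau,\label{e2}\\
\vt\,M_2=M_4\,,\qquad\qquad2\dot M_2=-M_2+3M_4+4M_5-4\vt M_3\,.\label{e3}
\end{gather}

\subsection{Rigidity}

\begin{prop}\label{p:rigid}
There is only one entire solution. It is given by $\vt\equiv\theta_*$ and $\psi=\Psi_{\theta_*}(|w|)$,
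with $\theta_*$ as in Theorem \ref{th:2}.
\end{prop}

\begin{proof}
Let $\theta_+$ and $\theta_-$ be the supremum and infimum of $\vt$ over all times and all entire
solutions. We shall prove that $\Delta=\theta_+-\theta_-$ vanishes.

\emph{Step 1: comparison.} By \eqref{e2}, two characteristics on the same side of $0$ carry ordered
values of $\psi$ in the distant past, and \eqref{e1} preserves this order. So $\psi$ decreases with
$|w|$. Let $W(\tau,\psi)$ be half the length of the superlevel set at height $\psi$, so that
$M_k=k\int_0^1\psi^{k-1}W\dd\psi$. Along a characteristic,
\begin{equation}\label{ratio}
\frac{\rm d}{{\rm d}\tau}\log\frac{|w|}{W_0(\psi)}
=\frac\vt2\Big(\frac3{1+\psi+\psi^2}-1\Big).
\end{equation}
The right-hand side decreases with $\psi$, hence so does $W/W_0$.

The numbers $m_k(0)=\int_0^\infty(1+w^2)^{-k/3}\dd w$ are Beta integrals:
\[
m_2(0)=3.642\ldots,\quad m_3(0)=\frac\pi2,\quad m_4(0)=1.120\ldots,\quad m_5(0)=0.910\ldots,\quad
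m_6(0)=\frac\pi4\,.
\]
Let $\theta^0=m_4(0)/m_2(0)<0.31$. The function $(4\psi^3-2\theta^0\psi)W_0$ has zero integral and
changes sign once, from negative to positive. Multiplying it by $W/W_0$, we get $M_4\leq\theta^0M_2$.
Thus $\theta_+<0.31$.

Using $\psi$ as the variable in \eqref{ratio} gives formula \eqref{W} for $|w|$, with $\theta$ replaced
inside the integral by past values of $\vt$. The integrand increases with $\theta$. Therefore
$W_{\theta_-}\leq W\leq W_{\theta_+}$, and
\begin{equation}\label{cmp}
m_k(\theta_-)\leq M_k\leq m_k(\theta_+)\,.
\end{equation}

\emph{Step 2: the moments.} In this step a prime denotes ${\rm d}/{\rm d}\theta$, and
$0\leq\theta\leq0.31$. Since
$1-\theta+t+t^2\geq\frac12+\frac74t\geq\big(\frac32t(2+t)\big)^{1/2}$, we have
\[
0\leq\p_\theta\log W_\theta(\psi)=\int_\psi^1\frac{(2+t)\dd t}{2t\,(1-\theta+t+t^2)^2}
\leq\frac13\Big(\frac1\psi-1\Big).
\]
Consequently
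\begin{equation}\label{mk}
0\leq m_k'\leq\frac13\Big(\frac k{k-1}\,m_{k-1}-m_k\Big)\qquad\mbox{for }k\geq4\,.
\end{equation}
The profile $\Psi_\theta$ is a stationary solution of \eqref{e1} with $\vt=\theta$. Multiplying that
equation by $\Psi_\theta$ and by $\Psi_\theta^2$, and integrating, gives
\begin{equation}\label{id}
(1-3\theta)\,m_2=4\,(m_5-\theta m_3)\,,\qquad\qquad(3-5\theta)\,m_3=6\,(m_6-\theta m_4)\,.
\end{equation}
As long as $m_3\leq2$, inequality \eqref{mk} yields in turn
\[
m_4'\leq0.52,\qquad m_4\leq1.29,\qquad m_5'\leq0.24,\qquad m_5\leq0.99,\qquad m_6'\leq0.14\,.
\]
Then \eqref{id} gives $m_3\leq6\,(0.786-0.98\,\theta)/(3-5\theta)<2$. By continuity, all these bounds
hold on $[0,0.31]$. Differentiating \eqref{id}, we also get
\[
(3-5\theta)\,m_3'=5m_3+6\,(m_6'-m_4-\theta m_4')\leq4.12\,,
\]
so that $m_3'\leq2.43$ for $\theta\leq0.26$.

\emph{Step 3: contraction.} Since $M_2$ is bounded on $\R$, by \eqref{e3} it lies between the infimum
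and the supremum of $3M_4+4M_5-4\vt M_3$. With \eqref{cmp}, this gives $M_2\geq7-8\theta_+$. Hence
\[
\theta_+(7-8\theta_+)\leq m_4(\theta_+)\leq1.121+0.52\,\theta_+\,.
\]
This inequality fails on $[0.26,0.31]$. So $\theta_+<0.26$ and $M_2\geq4.92$.

For the same reason, the oscillation of $M_2$ over all times and all entire solutions is at most
\[
\big(3\cdot0.52+4\cdot0.24+4\,(2+0.26\cdot2.43)\big)\,\Delta\leq13.1\,\Delta\,.
\]
From $\vt=M_4/M_2$ we deduce
\[
\Delta\leq\frac{0.52+0.26\cdot13.1}{4.92}\,\Delta\leq0.8\,\Delta\,.
\]
Thus $\Delta=0$. Call $\theta_*$ the common value of $\theta_\pm$. By Step 1,
$\psi=\Psi_{\theta_*}(|w|)$, and so $m_4(\theta_*)=\theta_*m_2(\theta_*)$. Also $\theta_*>0.14$,
because $M_4\geq1.12$ and $M_2\leq3\cdot1.29+4\cdot0.99$.

Conversely, by \eqref{id}, any root of $m_4=\theta m_2$ in $]0,1/3[$ defines an entire solution. It
must therefore equal $\theta_*$.
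\end{proof}

\subsection{Conclusion}

By Proposition \ref{p:rigid}, $\vt\to\theta_*$ and $\psi\to\Psi_{\theta_*}(|w|)$ locally uniformly as
$\tau\to\infty$. The first limit in Theorem \ref{th:2} follows from $\p_th_0^3=3(\vt-1)$.

Set $Z=\s_0/(k_0\,\delta h_0)$. Then $x-x_0=Z\int_0^w\psi$, and $\int_0^\infty\Psi_{\theta_*}=\infty$
by \eqref{tail}. This gives the second limit. Finally, $\dot Z/Z=-(1+\vt)/2$ while
$\dot h_0/h_0=-(1-\vt)$, so $Z=h_0^{3\beta+o(1)}=(t_*-t)^{\beta+o(1)}$. This completes the proof of
Theorem \ref{th:2}.

\end{document}
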